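\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}

\numberwithin{equation}{section}

\begin{document}

\title{Conformal invariance of the Twenty Vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Twenty Vertex model with uniform weights, that is the ice model on the triangular lattice, has a conformally invariant scaling limit at zero tilt. A level line of the height function imposed by the boundary conditions converges to SLE$_4$. With flat boundary conditions, the height function converges to $2/\pi$ times the Gaussian free field, and the region outside its outermost level lines converges to the carpet of CLE$_4$. The level lines form the loop $O(2)$ model on the hexagonal lattice at Nienhuis' critical point, so this establishes the case $n=2$ of the conjectured convergence of critical $O(n)$ interfaces to SLE. The proof rests on a positive sum rule, which follows from reflection positivity and two mirror symmetries of the lattice, and which forces height correlations to be harmonic at large distances.
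\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Triangular ice at large scales}

A configuration of the Twenty Vertex (20V) model \cite{Bax,Kel} is an orientation of the edges of the triangular lattice with three incoming and three outgoing arrows at every vertex. We work at the combinatorial point, where all configurations have the same weight. Di Francesco and Guitter \cite{DG} and Di Francesco \cite{DF} found that, for several boundary conditions of domain wall type, these configurations are as numerous as the domino tilings of suitable regions. The product formula conjectured in \cite{DF} has since been proved, see \cite{CHK}. These works also raise the question of what a large random configuration looks like, starting with its arctic curve \cite{DDG}.

For dominos, the description of large configurations includes the conformal invariance of the height fluctuations, proved by Kenyon \cite{Ken} by means of determinants. An equality of cardinalities does not carry this over to the 20V model, which is a Six Vertex (6V) model on the Kagome lattice with anisotropy $1/\sqrt2$, away from the free fermion point. In this paper we determine its scaling limit at zero tilt.

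The ice rule defines a height function $H$ on the faces: it increases by $1$ when one crosses an arrow pointing to the left, and decreases by $1$ otherwise. We take $H$ even on the up-pointing faces, whose centers form a triangular lattice $\T$. It is known that the level lines of $H$ restricted to $\T$ form the loop $O(n)$ model on the hexagonal lattice with $n=2$ and edge weight $1/\sqrt2$ (Lemma \ref{mapping} below). This is the endpoint of Nienhuis' critical line $1/\sqrt{2+\sqrt{2-n}}$ \cite{Nie}. Along this line, interfaces are conjectured to converge to Schramm--Loewner evolutions, and to SLE$_4$ when $n=2$ \cite{KN,Smi}. To our knowledge, the only case proved so far is the Ising model $n=1$ \cite{CDHKS}.

Two lines of earlier work are close to ours. Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} proved that the critical loop model has loops at all scales for $1\le n\le2$; for $n=2$ and larger edge weights see \cite{GM,GL}. Their theorem is the source of all our a priori estimates. For the 6V model on the square lattice, convergence of the height function to the Gaussian free field in the whole plane was proved by Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for anisotropy in $[-1,-1/2]$, and in \cite{OAI} for the weights $a=b=1$, $0<c\le2$. We take from \cite{DKLM} the idea of reading harmonicity off the joint spectral measure of the transfer matrix and the shift. There, that measure is constrained by a rotational invariance theorem based on the Yang--Baxter equation. Here it is constrained by an elementary sum rule. We then extend harmonicity to arbitrary boundary conditions, which gives access to bounded domains and to curves.

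\subsection{Outline of the paper and main results}

Section \ref{loopsec} contains the loop formulation and the crossing estimates. In Section \ref{sumsec} we prove the sum rule (Theorem \ref{sumrule}). It implies that the Laplacian of the height is asymptotically uncorrelated with everything on the other side of a lattice line. In Section \ref{harmsec} we replace the line by a closed contour carrying any boundary condition (Theorem \ref{harmthm}).

Section \ref{slesec} treats the interface. A \emph{polygon} is a Jordan domain bounded by a circuit of $\delta\T$. Given the midpoints $a,b$ of two of its boundary edges, the \emph{step boundary condition} sets $H=2$ on the boundary sites of the left arc from $a$ to $b$, and $H=0$ on those of the right arc. It forces a level line $\gamma$ from $a$ to $b$. Let $\D$ be the unit disc.

\begin{thm}\label{slethm}
Let $(\Omega_\delta,a_\delta,b_\delta)$ be uniformly bounded polygons of mesh $\delta\to0$. Suppose that conformal maps $\psi_\delta:(\D,-1,1)\to(\Omega_\delta,a_\delta,b_\delta)$ converge locally uniformly to a conformal map $\psi$. Let $\gamma_\delta$ be the level line of the uniform 20V model with step boundary condition. Then $\psi_\delta^{-1}(\gamma_\delta)$ converges in law to chordal SLE$_4$ in $(\D,-1,1)$, for the uniform distance on curves modulo reparameterization. In particular, if $\psi_\delta\to\psi$ uniformly, then $\gamma_\delta$ converges to SLE$_4$ in $\psi(\D)$.
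\end{thm}

Section \ref{gffsec} treats the \emph{flat boundary condition}, in which $H=0$ at all sites of $\delta\T$ outside a finite set $D_\delta$. We write $H_\delta(z)$ for the height at the site of $\delta\T$ nearest to $z$. Let $\cG_\Omega$ be the Dirichlet Green function of $\Omega$, normalized by $\cG_\Omega(x,y)\sim-\log|x-y|$, and let $\Gamma_\Omega$ be the Gaussian free field with covariance $\cG_\Omega$.

\begin{thm}\label{gffthm}
Let $D_\delta\subset\delta\T$ be uniformly bounded sets whose complements are connected and converge, in the Hausdorff distance, to the complement of an open set $\Omega$. For distinct points $x_1,\dots,x_k\in\Omega$,
$$\E\big[H_\delta(x_1)\cdots H_\delta(x_k)\big]\longrightarrow\sum_{\rm pairings}\ \prod_{\{i,j\}}\frac4{\pi^2}\,\cG_\Omega(x_i,x_j),$$
and $H_\delta$ converges in law to $\frac2\pi\Gamma_\Omega$ in the Sobolev space $H^{-2}(\R^2)$.
\end{thm}

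\begin{thm}\label{clethm}
If moreover $\Omega$ is a Jordan domain, the set of points surrounded by no level line converges in law, in the Hausdorff distance, to the union of the complement of $\Omega$ and the carpet of CLE$_4$ in $\Omega$.
\end{thm}

Section \ref{concsec} discusses the scope of the method and what it leaves open.

\section{Loop formulation and crossing estimates}\label{loopsec}

\subsection{From arrows to loops}

The mesh is $1$ until Section \ref{slesec}. We write $\T=\Z e_0+\Z e_+$ with $e_0=1$ and $e_+=e^{i\pi/3}$, and we put $e_-=e_+-e_0$. The hexagon of sites within graph distance $r$ of $z$ is $\Lambda_r(z)$, and $\Lambda_r=\Lambda_r(0)$. The letters $c,C,\alpha$ denote positive constants.

\begin{lemma}\label{mapping}
Fix $H$ at the sites of $\T$ outside a finite set. Under the uniform 20V measure, $H/2$ is an integer function on $\T$ that changes by at most $1$ along each edge. Its probability is proportional to $2^{-J/2}$, where $J$ is the number of edges along which it changes.
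\end{lemma}

\begin{proof}
The three neighbors of a down-pointing face form a triangle of $\T$, and each edge of $\T$ lies in exactly one such triangle. If $H/2$ is constant on the triangle, there are two possible heights for the face. If it takes two consecutive values, there is one, and the triangle contributes $2$ to $J$. Otherwise there is none.
\end{proof}

We encode the level lines by spins. A configuration $\sigma\in\{+,-\}^\T$ that is constant outside a finite set defines disjoint \emph{loops} on the dual hexagonal lattice, separating opposite spins. Given such a configuration $\tau$ and a finite set $D$, let $\mu_D^\tau$ be the probability measure on configurations equal to $\tau$ off $D$, with weight
$$2^{\#\{\rm loops\}}\;2^{-(\text{total length of the loops})/2}.$$
Sites of $D$ are \emph{free} and the others are \emph{frozen}. We always give the loops independent uniform signs $\epsilon_\ell$, and put
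$$h=\sum_\ell\epsilon_\ell\,\one_{\inte\ell}.$$

If $\tau\equiv+$ and the complement of $D$ is connected, Lemma \ref{mapping} shows that $2h$ is the 20V height with flat boundary condition. For the step boundary condition, take $\tau=+$ on the left arc and $\tau=-$ elsewhere. Then $\gamma$ is part of the loop through $a$. If $a^\pm$ are the two boundary sites next to $a$, labeled by their spins, the 20V height is $2\tilde h$, where
\begin{equation}\label{step}
\tilde h=\big(h(a^+)-h(a^-)\big)\big(h-h(a^-)\big).
\end{equation}
The mean of $\tilde h(z)$ is the probability that $z$ lies to the left of $\gamma$.

\subsection{Monotonicity and couplings}\label{couplesec}

We recall the monotonicity found in \cite{DGPS}. The number of loops is the number of spin clusters minus one. Given all other spins, the odds that a site $z$ is $+$ are therefore
\begin{equation}\label{odds}
2^{\,c_--c_++(n_+-n_-)/2}.
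\end{equation}
Here $n_\pm$ is the number of $\pm$ neighbors of $z$, and $c_\pm$ is the number of $\pm$ clusters of $\T\setminus\{z\}$ containing them.

Change another site $y$ from $-$ to $+$. If $y$ is not adjacent to $z$, then $c_--c_+$ does not decrease. If it is adjacent, then $(n_+-n_-)/2$ increases by $1$, while $c_--c_+$ decreases by at most $1$. Indeed $c_+$ can grow only if both common neighbors of $y$ and $z$ are $-$, and $c_-$ can drop only if both are $+$. So \eqref{odds} is increasing. By Holley's criterion \cite{GHM}, $\mu_D^\tau$ increases with $\tau$ and satisfies the FKG inequality. Two ordered measures can be sampled as $\sigma\le\sigma'$ by revealing sites one at a time, in any adaptive order.

If the neighbors of a set are connected to each other and all have the same spin, the configurations inside and outside the set are conditionally independent. This gives the following \emph{freezing coupling} between $\sigma\sim\mu_D^\tau$ and $\sigma'\sim\mu_D^\tau(\,\cdot\mid+\text{ on }Z)$, for a connected set $Z\subset D$. Let $\cC$ consist of $Z$ and the revealed sites that are $-$ in $\sigma$. Reveal $Z$, and keep revealing the free neighbors of $\cC$. Suppose that at the end $\cC$ has no frozen $-$ neighbor, and let $\overline\cC$ be $\cC$ with its holes filled. The neighbors of $\overline\cC$ are connected and are $+$ in both samples. We can then take $\sigma=\sigma'$ off $\overline\cC$, so that the samples differ only by loops enclosing subsets of $\overline\cC$.

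\subsection{Crossing estimates}

We use the following special case of \cite[Theorems 1 and 2]{DGPS}.

\begin{thm}[\cite{DGPS}]\label{rsw}
There is $c>0$ such that for all $r\ge2$, with $\mu^-_{\Lambda_{3r}}$-probability at least $c$, a loop in the annulus between $\Lambda_r$ and $\Lambda_{2r}$ surrounds the origin.
\end{thm}

One side of such a loop is a $+$ circuit. By monotonicity and FKG, we can chain small circuits along any prescribed curve. Hence a parallelogram of fixed shape is crossed by a $+$ path, and an annulus of fixed shape contains a $+$ circuit, with probability bounded below at all large scales. This holds under any $\mu_D^\tau$ that has no frozen $-$ site in a proportional neighborhood of the curve. Using disjoint annuli, we get
\begin{equation}\label{arm}
\mu_D^\tau\big(\text{a $-$ path crosses }\Lambda_R\setminus\Lambda_r\big)\le C(r/R)^\alpha
\end{equation}
whenever the annulus has no frozen $-$ site. This also bounds the probability that a loop crosses the annulus. All these statements, and those below, hold with the two spins exchanged.

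\begin{lemma}\label{bdryarm}
Let $A=\Lambda_R\setminus\Lambda_r$ with $r\ge2$, and let $V$ be a union of components of $D\cap A$. Suppose that all frozen neighbors of $V$ lie in one cluster of frozen $+$ sites. Then a $-$ path crosses $A$ inside $V$ with $\mu_D^\tau$-probability at most $C(r/R)^\alpha$.
\end{lemma}

\begin{proof}
By monotonicity we may freeze all of $D\setminus V$ to $-$. Let $\tau'$ be $+$ on $A\setminus V$ and on the $+$ neighbors of $V$, and $-$ elsewhere. Its frozen $-$ sites form two clusters, one on each side of $A$. Let $\mu'$ be obtained from $\mu_V^{\tau'}$ by counting these two clusters as one, so that $\mu'(E)\le2\mu_V^{\tau'}(E)$ for every event $E$.

Our measure has the same spins next to $V$ as $\mu'$. It has at least as many outside $+$ connections and at most as many outside $-$ connections. By \eqref{odds} and Holley's criterion it dominates $\mu'$. Now apply \eqref{arm} to $\mu_V^{\tau'}$.
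\end{proof}

\begin{lemma}\label{mixing}
Let $Q$ be a compact convex set and $Q'$ a convex neighborhood of $Q$. For large $n$, any two boundary conditions on $nQ'$ give probabilities within a bounded ratio to every event depending on the spins in $nQ$. Moreover, any two boundary conditions on $\Lambda_R$ give laws in $\Lambda_r$ at total variation distance at most $C(r/R)^\alpha$.
\end{lemma}

\begin{proof}
Comparing both boundary conditions with their maximum, we may assume that they are ordered. Sample $\sigma\le\sigma'$ by exploring the $-$ sites of $\sigma$ connected to the outside, together with their neighbors. If $\sigma$ has a $+$ circuit around the inner set, the two samples can be made equal on that set. With \eqref{arm}, this proves the second claim.

Given the spins of $\sigma$ in $nQ$, the circuit has probability at least $c$. Hence ${\rm Prob}(\sigma'\in E)\ge c\,{\rm Prob}(\sigma\in E)$. The reverse bound follows in the same way from a $-$ circuit of $\sigma'$.
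\end{proof}

\begin{lemma}\label{number}
If $\Lambda_{3r}$ has no frozen $-$ site, the maximal number of disjoint arcs of loops crossing $\Lambda_{2r}\setminus\Lambda_r$ has exponential tails, uniformly in $r$, $D$ and $\tau$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Each arc crosses the short way, say from top to bottom, one of a bounded number of lattice parallelograms $P$ of size comparable to $r$. We choose them so small that the parallelogram $P'$, obtained by adding a copy of $P$ on its left and on its right, lies in $\Lambda_{3r}$.

If $j$ arcs cross $P$, then $P$ has at least $j-1$ monochromatic top-to-bottom crossings of alternating spins. Discover such crossings from left to right, always taking the leftmost one available. This reveals nothing to the right of the last crossing found. Suppose that this crossing is $+$. To bound the probability of a further $-$ crossing, we may freeze the complement of $P'$ to $-$. The spins of $P'$ on the left of the $+$ crossing then have no influence on its right, and may be set to $+$. The resulting law dominates $\mu^-_{P'}$, under which $P$ has a left-to-right $+$ crossing with probability at least $c$. So the search stops with probability at least $c$ after each $+$ crossing.
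\end{proof}

For flat boundary conditions, it follows that the number of loops of diameter at least $r$ meeting $\Lambda_{10r}(x)$ has bounded moments of all orders. Let $N(x,y)$ be the number of loops surrounding both $x$ and $y$, and let $d(x)$ be the distance from $x$ to the frozen sites. These loops have diameter at least $|x-y|$ and pass within about $d(x)$ of $x$. Sorting them by diameter, and using \eqref{arm}, we obtain
\begin{equation}\label{nest}
\begin{split}
\|N(x,y)\|_{L^p}&\le C_p\Big(1+\log_+\frac{d(x)}{1+|x-y|}\Big),\\
{\rm Prob}\big(N(x,y)>0\big)&\le C\Big(\frac{d(x)}{|x-y|}\Big)^\alpha .
\end{split}
\end{equation}

\subsection{The model in the whole plane}

The measures $\mu_D^+$ decrease as $D$ increases to $\T$. Their limit is therefore invariant under all symmetries of $\T$. By \eqref{arm} the diameters of the loops through a given edge are tight, so the joint law of the spins and of the increments of $h$ along edges also converges. We call the limit $\PP$. An \emph{observable} is a function of finitely many spins and increments. Our finite volume bounds on observables remain valid under $\PP$.

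The variance $v(w)=\E[(h(w)-h(0))^2]$ is the mean number of loops separating $0$ from $w$. Sorting these loops by diameter gives
\begin{equation}\label{logbound}
v(w)\le C\log(2+|w|).
\end{equation}

\section{A sum rule for height correlations}\label{sumsec}

\subsection{Spectral representation}

We use the construction of Osterwalder and Schrader \cite{OS}. \emph{Row} $j$ is the set $je_++\Z e_0$. Let $\T^+$ be the union of the rows $j\ge0$, and let $\theta$ be the reflection in row $0$. By Lemma \ref{mapping}, in a flat hexagon centered at $0$ the two halves are independent given the heights on row $0$, and their laws are mirror images. Hence
$$\langle F,G\rangle=\E\big[\,\overline{\theta F}\;G\,\big]$$
is positive semidefinite on observables supported in $\T^+$. It defines a Hilbert space, in which $\|F\|^2\le\E|F|^2$.

For $w\in\T^+$, the translation $T_w$ has adjoint $T_{w^*}$, where $w^*=-\theta w$. It is a contraction. Indeed $R=T_{w+w^*}$ is symmetric, so
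$$\|RF\|\le\|F\|^{1-2^{-j}}\,\|R^{2^j}F\|^{2^{-j}},$$
and $\|R^{2^j}F\|$ is bounded in $j$. Thus $\|T_wF\|^2=\langle F,RF\rangle\le\|F\|^2$.

The operator $T_{e_0}$ is unitary, and $T_{e_+}$ is normal with adjoint $T_{e_-}$. The joint spectrum of $(T_{e_+},T_{e_0})$ consists of pairs $(s,u)$ with
$$|s|\le1,\qquad|u|=1,\qquad s=u\bar s .$$
For $w=je_++me_0$, the operator $T_w$ acts as multiplication by $\chi_w=s^ju^m$. Put $\lambda=|1-s|$. The relation $s=u\bar s$ gives $|1-u|\le2\lambda$, and so $|1-\chi_w|\le C|w|\lambda$.

\begin{lemma}\label{spectral}
There is a positive measure $\nu$ on $\{\lambda>0\}$, with $\nu(\lambda\ge t)\le C\log(2/t)$ for $0<t\le1$, such that
\begin{equation}\label{rep}
\begin{split}
\Big\|\sum_xg(x)h(x)\Big\|^2&=\int\Big|\sum_xg(x)\chi_x\Big|^2d\nu,\\
v(w)&=2\int\re(1-\chi_w)\,d\nu
\end{split}
\end{equation}
for all $w\in\T^+$ and all finitely supported $g$ on $\T^+$ with sum zero.
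\end{lemma}

\begin{proof}
The vectors $b_w=h(w)-h(0)$ satisfy $b_{w+w'}=b_w+T_wb_{w'}$. Hence
$$(1-T_{e_+})\,b_w=(1-T_w)\,b_{e_+}.$$
The spectral component of $b_w$ on $\{\lambda=0\}$ is additive in $w$, so it vanishes by \eqref{logbound}. Let $\nu$ be $\lambda^{-2}$ times the spectral measure of $b_{e_+}$. Then
$$\langle b_{w^*},b_{w'}\rangle=\int(1-\chi_w)(1-\chi_{w'})\,d\nu,$$
which gives the first formula.

In particular $\int|1-s^j|^2d\nu\le v(je_+)$. The average of $|1-s^j|^2$ over $1\le j\le J$ is at least $1/4$ when $\lambda\ge4/J$, because the average of $s^j$ then has modulus at most $1/2$. This gives the bound on $\nu$.

It follows that $\int\lambda\,d\nu<\infty$, and that $\tilde v(w)=2\int\re(1-\chi_w)\,d\nu$ grows at most logarithmically. By the definition of the scalar product,
$$2\langle b_{w^*},b_{w'}\rangle=v(w)+v(w')-v(w+w').$$
The integral formula gives the same identity for $\tilde v$. So $v-\tilde v$ is additive on $\T^+$ and sublinear, hence zero.
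\end{proof}

\subsection{The sum rule}

Let $\Delta$ be the graph Laplacian of $\T$. On the rows $j\ge1$ we have $\Delta\chi_x=L\,\chi_{x-e_+}$, where
$$L=1+u+su+\bar s+s^2+|s|^2-6s .$$
For $\lambda\le1/10$ write $s=e^{-p+iq}$, so that $u=e^{2iq}$ and $p^2+q^2$ is comparable to $\lambda^2$. Then
\begin{equation}\label{lap}
L=s\,(4\cosh p\cos q+2\cos2q-6)=2(p^2-3q^2)+O(\lambda^3).
\end{equation}
The next theorem says that near $\lambda=0$ the measure $\nu$ concentrates on the harmonic modes $p^2=3q^2$.

\begin{thm}\label{sumrule}
We have $\displaystyle\int|L|^2\lambda^{-4}\,d\nu<\infty$.
\end{thm}

\begin{proof}
The reflection in the line $\R e_+$ exchanges $e_0$ and $e_-$. The reflection in the line $\R(e_0+e_+)$ exchanges $e_0$ and $e_+$. So for all $j\ge0$,
\begin{align*}
v(je_++e_0)&=v(je_++e_-),\\
v\big(j(e_0+e_+)+3e_0\big)&=v\big(j(e_0+e_+)+3e_+\big).
\end{align*}
Insert \eqref{rep}, multiply by $(1-t)^j$ with $0<t<1$, and sum over $j$. Subtracting the two results gives
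\begin{equation}\label{rule}
\int\Phi_t\,d\nu=0,\qquad\Phi_t=\re\Big(\frac{u^3-s^3}{1-(1-t)su}-\frac{u-\bar s}{1-(1-t)s}\Big).
\end{equation}

The functions $\Phi_t$ are uniformly bounded. Indeed $|1-z|\le2|1-(1-t)z|$ whenever $|z|\le1$, and $|u-\bar s|\le3\lambda$. Also $z=su$ satisfies $z=u^3\bar z$ and $s^3=z^3u^{-3}$, whence $|u^3-s^3|\le7|1-z|$. The region $\lambda>1/10$ has finite measure, so its contribution to \eqref{rule} is bounded.

For $\lambda\le1/10$, the quantity $|1-su|$ is comparable to $\lambda$, and
\begin{equation}\label{square}
\begin{split}
\Phi_0&=\re\Big(3\,\frac{p+iq}{p-3iq}-\frac{p+3iq}{p-iq}\Big)+O(\lambda)\\
&=\frac{2\,(p^2-3q^2)^2}{(p^2+q^2)(p^2+9q^2)}+O(\lambda).
\end{split}
\end{equation}
In the same region,
$$\big|\Phi_t-\Phi_0\one_{\lambda\ge t}\big|\le C\min(\lambda/t,\,t/\lambda).$$
Let $I(t)=\int\min(\lambda/t,t/\lambda)\,d\nu$. By Lemma \ref{spectral},
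$$\int_{t_0}^1I(t)\,\frac{dt}t\le2\int\min(1,\lambda/t_0)\,d\nu\le C\log(2/t_0).$$
So $I$ is bounded along some sequence $t\to0$. By \eqref{rule}, the integral of $\Phi_0$ over $\{t\le\lambda\le1/10\}$ is bounded along this sequence. The main term of \eqref{square} is nonnegative and $\lambda$ is integrable, so the main term is integrable. The theorem now follows from \eqref{lap}.
\end{proof}

\subsection{The Laplacian of the height}

For a smooth compactly supported function $\varphi$, put $\varphi_n(x)=\varphi(x/n)$ and
\begin{equation}\label{defX}
X_n=\sum_x\Delta\varphi_n(x)\,h(x).
\end{equation}
The coefficients sum to zero, so $X_n$ is an observable.

\begin{cor}\label{null}
If $\varphi$ is supported in the open upper half-plane, then $\|X_n\|\to0$.
\end{cor}

\begin{proof}
We have $\sum_x\Delta\varphi_n(x)\chi_x=L\sum_x\varphi_n(x)\chi_{x-e_+}$. Since $|\chi|\le1$, the last sum is $O(n^2)$. Three summations by parts in the direction $e_+$ show that it is also $O(n^{-1}\lambda^{-3})$. Therefore
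$$\|X_n\|^2\le C\int\frac{(n\lambda)^4}{(1+n\lambda)^6}\,\frac{|L|^2}{\lambda^4}\,d\nu,$$
which tends to $0$ by dominated convergence.
\end{proof}

\section{Harmonicity for arbitrary boundary conditions}\label{harmsec}

From now on $\varphi$ is fixed, has integral $1$, and is supported in the interior of the disc $Q^0=\{|z|\le1/2\}$. We have
$$X_n=\sum_\ell\epsilon_\ell Y_\ell,\qquad Y_\ell=\sum_{x\in\inte\ell}\Delta\varphi_n(x).$$
Here $Y_\ell=0$ unless $\ell$ meets $nQ^0$, and $|Y_\ell|\le C\min\big(1,({\rm diam}\,\ell/n)^2\big)$. If a fixed neighborhood of $Q^0$, scaled by $n$, is free, Lemma \ref{number} shows that for $r\le n$ the mean number of loops of diameter at least $r$ meeting $nQ^0$ is $O(n^2/r^2)$. Summing over dyadic $r$, we get in that case
\begin{equation}\label{second}
\mu_D^\tau[X_n^2]\le C .
\end{equation}

A \emph{monomial} is a product of increments of $h$ along edges. Given the spins, a monomial $M$ is either zero or, up to sign, a product of some $\epsilon_\ell$. Hence
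\begin{equation}\label{bounded}
\big|\E[X_nM\mid\sigma]\big|\le\max_\ell|Y_\ell|\le C .
\end{equation}
We will show that $X_nM$ has small mean under any distant boundary condition.

\subsection{Between two obstacles}

The first step is a lattice form of the argument of Reeh and Schlieder \cite{RS}: we carry one obstacle around to the same side as the other.

\begin{lemma}\label{obstacles}
Let $Q^\pm$ be compact convex subsets of $\{\pm\im z\ge\sqrt3\}$. Let $E_n^\pm$ be nonempty events depending on the spins in $nQ^\pm$, and let $M_n^\pm$ be monomials supported there. Then
$$\E\big[X_nM_n^+M_n^-\mid E_n^+\cap E_n^-\big]\longrightarrow0 .$$
\end{lemma}

\begin{proof}
Put $F_n^\pm=M_n^\pm\one_{E_n^\pm}/\PP(E_n^\pm)$. For $w\in\T$ let
$$c_n(w)=\E\big[X_n\,F_n^+\;T_{nw}F_n^-\big],$$
and call $w$ \emph{null} if $c_n(w)\to0$. By Lemma \ref{mixing}, $\PP(E_n^+\cap E_n^-)\ge c\,\PP(E_n^+)\PP(E_n^-)$. So it suffices to show that $0$ is null.

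Every lattice line defines a Hilbert space as in Section \ref{sumsec}. Consider a product of some of our three factors whose rescaled supports are disjoint and lie on one side of such a line, at positive distance from it. Its norm is bounded in $n$. To see this, bound the monomials by $1$ and the product of $X_n$ with its mirror image by the mean of their squares. Then use \eqref{second} and Lemma \ref{mixing}.

\smallskip
(a) \emph{If $Q^-+w$ lies in $\{\im z\ge\sqrt3\}$ and is disjoint from $Q^+$, then $w$ is null.} This follows from the Cauchy--Schwarz inequality across row $n$ and Corollary \ref{null}.

\smallskip
(b) \emph{Let $d\in\T$ have length $\sqrt3$. Suppose that a line perpendicular to $d$ strictly separates $Q^-+w$ from $Q^0\cup Q^+$, with $d$ pointing towards $Q^-+w$. If $w+jd$ is null for all $j\ge j_0\ge1$, then $w$ is null.}

The vector $d$ is normal to a family of lattice lines. Take one of them in the middle of the gap. In its Hilbert space, $R=T_d$ is a positive contraction. For a small fixed $\beta>0$ we can write
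$$c_n(w+jd)=\big\langle A_n,R^{\,jn+\lfloor\beta n\rfloor}B_n\big\rangle,\qquad j\ge0,$$
with $A_n,B_n$ bounded in norm. The polynomial $P(y)=(1-y^{j_0})^N$ is $1$ plus a combination of powers $y^j$ with $j\ge j_0$. Hence
\begin{align*}
\limsup_n|c_n(w)|&=\limsup_n\big|\big\langle A_n,P(R^n)R^{\lfloor\beta n\rfloor}B_n\big\rangle\big|\\
&\le C\max_{0\le y\le1}y^{\beta/2}(1-y^{j_0})^N .
\end{align*}
Letting $N\to\infty$ proves (b).

\smallskip
Now take $d_1=-i\sqrt3$, $d_2=\sqrt3\,e^{-i\pi/6}$ and $d_3=\sqrt3\,e^{i\pi/6}$. Consecutive ones have positive scalar product. The separation required in (b) therefore holds for $(w,d)=(0,d_1)$, for $(j_1d_1,d_2)$ when $j_1$ is large, and for $(j_1d_1+j_2d_2,d_3)$ when $j_2$ is large in terms of $j_1$. Since $\im d_3>0$, (a) shows that $j_1d_1+j_2d_2+j_3d_3$ is null for all large $j_3$. Three applications of (b) show that $0$ is null.
\end{proof}

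\subsection{In a capped strip}

\emph{Rung} $j$ is the segment $\{je_0+me_+:|m|\le2n\}$. Let $\Sigma$ be the set of sites strictly inside the parallelogram bounded by the rows $\pm2n$ and by two rungs $j_-<0<j_+$. Fix an integer $K\ge100$. Each of the two \emph{caps} of $\Sigma$ consists of an end rung and the two extremities of the $Kn$ rungs next to it.

A boundary condition on $\Sigma$ pairs up the sign changes along the parallelogram, through the arcs of loops outside it. The law of the spins and increments in the parallelogram depends only on its boundary spins and on this pairing. A \emph{link} is an outside arc joining the top side to the bottom side.

\begin{lemma}\label{strip}
Fix $\rho$, $K$ and $k$. Consider strips with $Kn\le|j_\pm|\le2\rho n$, boundary conditions $\tau$ with at most $k$ links for which each cap is monochromatic, and monomials $M$ supported outside $\Sigma$. Then
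$$\limsup_{n\to\infty}\ \sup_{\Sigma,\tau,M}\big|\mu_\Sigma^\tau[X_nM]\big|\le C(k+2)\,e^{-cK},$$
where $c,C$ do not depend on $\rho,K,k$.
\end{lemma}

\begin{proof}
The signs of the loops lying entirely outside $\Sigma$ are independent of the rest. Along an outside arc, one increment determines all the others. So we may assume that $M=M^+M^-$, with $M^+$ supported on the top side and $M^-$ on the bottom side. We may also assume that there are exactly $k$ links. We will reproduce the pairing with two obstacles.

\emph{Construction of the obstacles.} Prolong the top side by $Kn$ sites at both ends, keeping the spins of the caps. On the right, add $k$ further stretches of $2Kn$ sites, changing the spin at the start of each. Keep the pairs of $\tau$ that have both ends on the top side. Pair the $m$-th link from the right with the $m$-th new sign change. This is a noncrossing pairing of all sign changes of the prolonged side.

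Each pair encloses an interval of sites. Erect an equilateral triangle of sites on each interval. Two intervals are either nested with room at both ends, or separated by at least one site, so the outlines of their triangles are disjoint dual paths. In the large triangle erected on the whole prolonged side, there is thus a spin configuration whose interfaces are exactly these outlines. Let $E^+$ be the event that this configuration occurs. Define $E^-$ in the same way below the bottom side, with the new sign changes between the same rungs.

The two large triangles lie in $nQ^\pm$, for sets $Q^\pm$ depending only on $\rho,K,k$. By Lemma \ref{obstacles}, $\E[X_nM\mid E^+\cap E^-]\to0$ along any sequence of choices of $\Sigma,\tau,M$.

\emph{Closing the channel.} Between the obstacles runs a free channel. Consider the two end rungs of $\Sigma$ and the middle rung of each new stretch. Near each of these $k+2$ rungs both walls of the channel have the same spin. We freeze the rungs to these spins, one after the other. Each new compartment then has exactly two sign changes on its boundary, one on each wall, and they are necessarily joined. So the pairing seen from $\Sigma$ is that of $\tau$, and the mean of $X_nM$ has become $\mu_\Sigma^\tau[X_nM]$.

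It remains to bound the effect of freezing one rung, say to $+$. We use the freezing coupling, in a large finite volume. By \eqref{bounded}, the mean of $X_nM$ changes by at most $C$ times the probability that a $-$ path runs from the rung along the channel for a distance $Kn/2$. Such a path crosses at least $cK-1$ disjoint annuli of radii $5n$ and $10n$ centered on the axis. All frozen sites in these annuli are $+$, so each of them contains a $+$ circuit with conditional probability at least $c$. The probability is therefore at most $Ce^{-cK}$.
\end{proof}

\subsection{In a hexagon}

For $\rho$ a power of $2$, let
$$m_n(\rho)=\sup_{\tau,M}\big|\mu^\tau_{\Lambda_{\rho n}}[X_nM]\big|,\qquad m(\rho)=\limsup_{n\to\infty}m_n(\rho),$$
where $\tau$ is arbitrary and $M$ is any monomial supported outside $\Lambda_{\rho n}$. These numbers are bounded, by \eqref{bounded}. By conditioning, $m_n(\rho)$ also bounds $|\mu_D^\tau[X_nM]|$ for every $D\supset\Lambda_{\rho n}$.

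\begin{thm}\label{harmthm}
We have $m(\rho)=O(\rho^{-3})$.
\end{thm}

\begin{proof}
It suffices to show that for large $\rho$,
\begin{equation}\label{contract}
m(2\rho)\le\tfrac1{16}\,m(\rho)+Ce^{-c\sqrt\rho}.
\end{equation}
Let $B=\Lambda_{2\rho n}$ and $B'=\Lambda_{\rho n}$, and take any $\tau$ and $M$ outside $B$. We will build a capped strip without revealing any site of $B'$. Whenever the construction fails, the conditional mean of $X_nM$ is then still bounded by $m_n(\rho)$.

\emph{Step 1: exploration.} As long as a free site of $B\setminus B'$ forms a triangle with two frozen sites of opposite spins, reveal its spin and regard it as frozen. Each revealed site is joined to the outside of $B$ by a monochromatic frozen path. In particular, the frozen set remains connected.

At the end, call \emph{pockets} the components of the free part of $B\setminus B'$. The neighbors of a pocket are frozen or lie in $B'$. The frozen set and $B'$ are disjoint and connected, so by planarity the frozen neighbors form a single walk along the boundary of the pocket. By the stopping rule, this walk is monochromatic.

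Consider also the closed walk of frozen sites around the free component containing $B'$. Its spin can change only along an edge that forms a triangle with a site of $B'$. This edge, together with the monochromatic paths from its two ends, cuts $B$ in two. The loop through the edge enters the part that does not contain $B'$, and can leave it only by leaving $B$. So distinct sign changes of the walk give disjoint arcs crossing $B\setminus B'$.

Call the exploration \emph{good} if this closed walk has at most $k$ sign changes, and no frozen site lies within $\eta\rho n$ of the two corners $\pm\rho n\,e_0$ of $B'$. By \eqref{arm}, and by Lemma \ref{number} applied to finitely many smaller annuli, we can fix $\eta$ and $k$, independently of $\rho$, so that the exploration is good with probability at least $31/32$.

\emph{Step 2: the caps.} Suppose that the exploration is good, and put $K=\lceil\sqrt\rho\rceil$. Let $j_-\le j\le j_+$ be the maximal range of rungs around $0$ that contain no frozen site. It defines a strip $\Sigma$, with caps $Z_\pm$. For large $\rho$, each cap is at distance at least $\eta\rho n/4$ from $B'$. It lies in a pocket and has a frozen neighbor. We freeze $Z_+$, and then $Z_-$, to the spin of the frozen neighbors of its pocket.

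Say that this spin is $+$. Run the freezing coupling, and declare failure as soon as $\cC$ reaches distance $\eta\rho n/8$ from the cap. Until then $\cC$ stays in the pocket, whose frozen neighbors lie in one frozen $+$ cluster. By Lemma \ref{bdryarm}, failure has probability at most $C(K/\eta\rho)^\alpha$, which is less than $1/128$ for large $\rho$.

If the coupling succeeds, $\overline\cC$ avoids $B'$. It also contains no frozen site, because the frozen set is connected. So $\E[X_nM\mid\sigma]$ is the same for the two samples. If it fails, $B'$ is still free, and both conditional means are bounded by $m_n(\rho)$. Freezing the two caps therefore changes the mean of $X_nM$ by at most $m_n(\rho)/32$.

\emph{Step 3: conclusion.} Condition on all spins outside $\Sigma$. The closed walk of Step 1 provides a path outside $\Sigma$ that joins the two caps and has at most $k$ sign changes. Every link crosses this path, so there are at most $k$ links, and Lemma \ref{strip} applies. Adding its bound to the two errors of size $m_n(\rho)/32$ gives \eqref{contract}.
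\end{proof}

The exponent $3$ exceeds the order of the Laplacian, and this is what yields harmonicity.

\begin{cor}\label{harmcor}
Let functions $f_\delta$ on $\delta\T$ converge locally uniformly to a continuous function $f$ on an open set. Suppose that, locally uniformly in $z\in\delta\T$ and for some $r>0$,
$$\Big|\sum_{x\in\T}\Delta\varphi_n(x)\,f_\delta(z+\delta x)\Big|\le C\,m_n(\rho)\qquad\text{for }n=\lfloor r/(\rho\delta)\rfloor$$
and all large $\rho$. Then $f$ is harmonic.
\end{cor}

\begin{proof}
Put $\varepsilon=r/\rho$ and let $\delta\to0$. Theorem \ref{harmthm} gives
$$\int\nabla^2\varphi(w)\,f(z+\varepsilon w)\,dw=O(\varepsilon^3).$$
The left side is $\varepsilon^2$ times a mollification of $\nabla^2f$ at scale $\varepsilon$. So $\nabla^2f=0$ in the sense of distributions.
\end{proof}

\section{Convergence of the level line}\label{slesec}

\subsection{The martingale observable}

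Conditioning on an initial segment of $\gamma$ freezes the sites on its left to $+$ and those on its right to $-$. The frozen $+$ sites still form one cluster. In the next lemma, $\Omega_\delta$ may be a polygon slit along such a segment, with $a_\delta$ at the tip.

\begin{lemma}\label{observable}
Under the assumptions of Theorem \ref{slethm}, the probability $f_\delta(z)$ that $z$ lies to the left of $\gamma_\delta$ converges, locally uniformly in $\Omega=\psi(\D)$, to the harmonic measure $f(z)$ of the left side.
\end{lemma}

\begin{proof}
The difference $|f_\delta(z)-f_\delta(z')|$ is at most the probability that $\gamma_\delta$ passes between $z$ and $z'$. By \eqref{arm}, every sequence of meshes has a subsequence along which $f_\delta$ converges locally uniformly to a continuous function. By \eqref{step}, the sum in Corollary \ref{harmcor} is the mean of a translate of $X_n$ times one increment on the boundary. So the limit is harmonic.

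We identify its boundary values. Let $\zeta$ lie on the open left arc of $\partial\D$, and let $z=\psi(\zeta')$ with $\zeta'$ close to $\zeta$. By Beurling's estimate, a curve of diameter $t$ in $\Omega_\delta$ has a preimage of diameter $O(\sqrt t)$, uniformly in $\delta$. So there is $R>0$, depending only on $\zeta$, such that for small $\delta$ no curve of diameter at most $4R$ in $\Omega_\delta$ joins $z$ to the right side. On the other hand, $r={\rm dist}(z,\partial\Omega)$ tends to $0$ as $\zeta'\to\zeta$.

Among the free sites in the hexagon of radius $R$ around $z$, the component of $z$ has only $+$ frozen neighbors. If $z$ is to the right of $\gamma_\delta$, then $\gamma_\delta$ crosses a shortest path from $z$ to the frozen sites. The $-$ sites along $\gamma_\delta$ then contain a path in this component, from distance $O(r)$ to the boundary of the hexagon. Lemma \ref{bdryarm} gives $1-f_\delta(z)\le C(r/R)^\alpha$. So the limit tends to $1$ on the left arc, and likewise to $0$ on the right arc. Being bounded and harmonic, it equals $f$.
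\end{proof}

\subsection{Proof of Theorem \ref{slethm}}

We use the criterion of Kemppainen and Smirnov \cite[Theorem 1.5 and Corollary 1.7]{KS}. Stop the curve at any stopping time, and take an annulus whose inner circle meets the boundary of the slit domain. A crossing of the annulus is \emph{unforced} if it lies in a component of the intersection of the annulus with the slit domain that does not separate the tip from $b_\delta$. Suppose that an unforced crossing has conditional probability less than $1/2$ whenever the ratio of the radii exceeds a constant. Then the curves $\psi_\delta^{-1}(\gamma_\delta)$ are tight, every subsequential limit is a Loewner curve, and the driving functions converge along with the curves.

To check the hypothesis, we may assume that the inner radius is at least $c\delta$, since the curve comes closer to the boundary only at its two ends. A component that does not separate the tip from $b_\delta$ cannot touch both sides of the boundary. Consider those that avoid the right side, and let $V$ be the set of their free sites in a slightly smaller hexagonal annulus. All frozen neighbors of $V$ are $+$. A crossing of one of these components by $\gamma_\delta$ is accompanied by a $-$ crossing inside $V$, which is unlikely by Lemma \ref{bdryarm}. The components that avoid the left side are treated in the same way. So the criterion applies.

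The limit is identified as for the harmonic explorer of Schramm and Sheffield \cite{SS1}. Map $(\D,-1,1)$ to the upper half-plane with marked points $0,\infty$. Let $W_t$ and $g_t$ be the driving function and the Loewner maps of a subsequential limit. Stop when $t$ or $|W_t|$ reaches a given bound, and take $z$ with $\im z$ large.

The conditional probability that the point corresponding to $z$ lies to the left of $\gamma_\delta$, given the curve up to time $t$, is a bounded martingale. Convergence of the driving functions implies convergence of the uniformizing maps of the slit domains. By Lemma \ref{observable}, the martingale therefore converges to $\frac1\pi\arg(g_t(z)-W_t)$, which is again a martingale. As $z\to\infty$,
$$\arg\big(g_t(z)-W_t\big)=\arg z-\im\Big(\frac{W_t}z+\frac{W_t^2-4t}{2z^2}\Big)+O(|z|^{-3}).$$
So $W_t$ and $W_t^2-4t$ are continuous local martingales. By L\'evy's theorem $W/2$ is a standard Brownian motion, and the limit is SLE$_4$. \qed

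\section{Convergence of the height function}\label{gffsec}

\subsection{Moments}

As in \cite{Ken,DKLM}, we identify the field through its moments. For flat boundary conditions put $G_k^\delta(x_1,\dots,x_k)=\E[h(x_1)\cdots h(x_k)]$. Averaging over the signs gives
\begin{equation}\label{wickbound}
0\le\E\big[h(x_1)\cdots h(x_k)\mid\sigma\big]\le\sum_{\rm pairings}\ \prod_{\{i,j\}}N(x_i,x_j).
\end{equation}

\begin{lemma}\label{wick}
Every sequence of meshes tending to $0$ has a subsequence along which the following holds, for some constant $\kappa\ge0$.
\begin{enumerate}
\item For all $D_\delta$ and $\Omega$ as in Theorem \ref{gffthm}, $G_k^\delta$ converges at distinct points to $\sum_{\rm pairings}\prod_{\{i,j\}}\kappa\,\cG_\Omega(x_i,x_j)$.
\item For the step boundary condition on regular lattice hexagons converging to $(\Omega,a,b)$, with $a\ne b$, we have
$$\E\big[\tilde h(x)\tilde h(y)\big]\to f(x)f(y)+\kappa\,\cG_\Omega(x,y).$$
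\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Compactness.} By \eqref{nest} and \eqref{wickbound}, $G_k^\delta$ is bounded away from the diagonals and is small when $x_1$ is near $\partial\Omega$. Moving $x_1$ slightly changes the conditional expectation in \eqref{wickbound} only if a loop surrounding another $x_j$ passes close to $x_1$. This is unlikely, by \eqref{arm}. So there are subsequential limits $G_k$, continuous off the diagonals and vanishing on the boundary.

\emph{Harmonicity.} Let $B$ be a small hexagon around $x_1$, whose threefold enlargement lies in $\Omega$ and avoids the other points. Condition on the spins outside $B$. For $j\ge2$, compute $h(x_j)$ by adding increments along a path that starts at a frozen site and avoids the enlargement.

A loop that does not meet $B$ contributes $\epsilon_\ell\one_{x_j\in\inte\ell}$. An outside arc of a loop meeting $B$ contributes $0$ or $\pm1$ times the increment across one of its edges. It contributes only if it reaches the path, and the number of such arcs has bounded moments by Lemma \ref{number}.

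After averaging over the signs of the loops that do not meet $B$, the product $h(x_2)\cdots h(x_k)$ is therefore a combination of monomials supported outside $B$. By \eqref{nest} and \eqref{wickbound}, the sum of the absolute values of the coefficients has bounded mean. Corollary \ref{harmcor} shows that $G_k$ is harmonic in $x_1$ away from $x_2,\dots,x_k$.

\emph{Singularities.} Let $x_1$ approach $x_2$, the other points being fixed. Let $N_j$ count the loops of diameter in $(2^{-j-1},2^{-j}]$ surrounding both $x_1$ and $x_2$, and put $F=\E[h(x_3)\cdots h(x_k)\mid\sigma]$. Small loops around $x_1$ or $x_2$ surround none of the other points. So for a large fixed $j_0$,
$$G_k^\delta=\sum_{j\ge j_0}\E[N_jF]+O(1).$$

Condition on the spins at distance more than $2^{-j/2}$ from $x_2$. By Lemmas \ref{mixing} and \ref{number}, the conditional mean of $N_j$ is within $O(2^{-cj})$ of its mean under $\PP$. By \eqref{arm}, $F$ is within $O(2^{-cj})$ in $L^2$ of a function of these spins, obtained by discarding the loops that come within $2^{1-j/2}$ of $x_2$. Summing over $j$ gives
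\begin{equation}\label{ope}
G_k^\delta(x_1,\dots,x_k)=\omega_\delta(x_1-x_2)\,G_{k-2}^\delta(x_3,\dots,x_k)+O(1),
\end{equation}
uniformly in $x_1$ and in small $\delta$. Here $\omega_\delta(x)$ is the mean number, under $\PP$, of loops of diameter at most $1$ surrounding $0$ and $x$. It does not depend on the domain.

Choose a subsequence along which $G_2^\delta$ converges in one fixed domain. For fixed $x_2$, the limit is harmonic in $x_1\ne x_2$, vanishes on the boundary, and has at most a logarithmic singularity. So it is a multiple $\kappa$ of the Green function. By \eqref{ope}, all limit points of $\omega_\delta(x)$ along this subsequence are $-\kappa\log|x|+O(1)$. By \eqref{ope} again and the maximum principle, every limit in every domain satisfies
$$G_k(x_1,\dots,x_k)=\kappa\sum_{j=2}^k\cG_\Omega(x_1,x_j)\,G_{k-2}(x_2,\dots,\widehat{x_j},\dots,x_k).$$
This proves (1).

For (2), $\E[\tilde h(x)\tilde h(y)]$ is the probability that $x$ and $y$ are both to the left of $\gamma_\delta$, plus the mean number of the other loops surrounding both. The bounds \eqref{nest} hold for these loops conditionally on $\gamma_\delta$, and the three steps above apply, with paths starting at $a^-$. Any limit, minus $f(x)f(y)$, is therefore harmonic in $x\ne y$ with singularity $-\kappa\log|x-y|$. It is bounded near $\partial\Omega$, and by Lemma \ref{observable} it vanishes on $\partial\Omega\setminus\{a,b\}$. So it equals $\kappa\,\cG_\Omega$.
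\end{proof}

\subsection{Proof of Theorem \ref{gffthm}}

We first compute $\kappa$. In the setting of Lemma \ref{wick}(2), given $\gamma_\delta$, the remaining loops are those of the flat model on the remaining free sites. By Theorem \ref{slethm}, Lemma \ref{wick} and dominated convergence,
\begin{equation}\label{constant}
\begin{split}
f(x)f(y)+\kappa\,\cG_\Omega(x,y)={}&{\rm Prob}(x,y\text{ are left of }\gamma)\\
&+\kappa\,\E\big[\cG_{\Omega\setminus\gamma}(x,y)\big],
\end{split}
\end{equation}
where $\gamma$ is SLE$_4$. Since $\E[\cG_{\Omega\setminus\gamma}]<\cG_\Omega$, at most one value of $\kappa$ satisfies this equation.

That value is given by the computation behind the coupling of SLE$_4$ with the free field \cite{SS2}. In the half-plane, put
$$f_t(x)=\frac1\pi\arg\big(g_t(x)-W_t\big),\qquad P_t(x)=\im\frac2{g_t(x)-W_t},$$
and let $\cG_t$ be the Green function of the slit domain. It\^o's formula and Loewner's equation give
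$$d\langle f(x),f(y)\rangle_t=\pi^{-2}P_t(x)P_t(y)\,dt,\qquad d\cG_t(x,y)=-P_t(x)P_t(y)\,dt .$$
So $f_t(x)f_t(y)+\pi^{-2}\cG_t(x,y)$ is a bounded martingale. Letting $t\to\infty$ gives \eqref{constant} with $\kappa=\pi^{-2}$.

Thus $\kappa=\pi^{-2}$ for every subsequence. As $H=2h$, this proves the formula for the correlations. By \eqref{nest} and \eqref{wickbound}, they are dominated by products of logarithms. Hence all moments of $H_\delta$ integrated against a test function converge to the Gaussian ones. The same bound shows that $\E\|H_\delta\|^2_{H^{-1}}$ is bounded. Since the supports are uniformly bounded, the laws are tight in $H^{-2}(\R^2)$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{clethm}}

We use the following characterization by Aru, Sep\'ulveda and Werner \cite{ASW} of the Miller--Sheffield coupling, stated in our normalization. Let $A$ be a random closed connected set containing the complement of $\Omega$. Suppose that $\Gamma_\Omega=\Gamma'+\Gamma''$, where $\Gamma'$ is a function equal to $0$ on $A$ and to $\pm\pi$ on each component of $\Omega\setminus A$. Suppose also that, given $(A,\Gamma')$, the field $\Gamma''$ is a Gaussian free field in $\Omega\setminus A$. Then $A\cap\overline\Omega$ is the carpet of a CLE$_4$.

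Let $A_\delta$ be the set of points surrounded by no loop. Write $h=h'+h''$, where $h'$ is the contribution of the outermost loops. Along a subsequence, $(A_\delta,\pi h',\pi h'')$ converges in law to a triple $(A,\Gamma',\Gamma'')$. The set $A$ is connected and contains the complement of $\Omega$. By Theorem \ref{gffthm}, $\Gamma'+\Gamma''$ is a Gaussian free field in $\Omega$.

If $A_\delta$ comes within distance $r$ of a point of $\Omega$, a $+$ path joins the boundary to the $O(r)$-neighborhood of this point. By \eqref{arm}, $A\cap\Omega$ therefore has zero area. Any compact connected subset of $\Omega\setminus A$ eventually lies inside a single outermost loop. Since $|h'|\le1$, it follows that $\Gamma'$ has the required form.

Given the outermost loops and their signs, $h''$ is the flat height function on the sites that lie inside these loops and are not adjacent to them. The complement of this set is connected and converges to $A$. Applying Theorem \ref{gffthm} conditionally, we find that $\Gamma''$ is a Gaussian free field in $\Omega\setminus A$ given $(A,\Gamma')$. The characterization above now identifies $A$. \qed

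\section{Discussion and Conclusion}\label{concsec}

\subsection{The value of the variance}

For the square lattice 6V model with anisotropy $\Delta_{6V}$, the covariance found in \cite{DKLM,OAI} is $-(\pi\arccos\Delta_{6V})^{-1}\log|x-y|$. At $\Delta_{6V}=1/\sqrt2$ the coefficient is $4/\pi^2$, in agreement with Theorem \ref{gffthm}. Our derivation of this number uses no Bethe ansatz. It is forced by the harmonicity of the correlations and the independence of the signs of the level lines.

\subsection{Scope of the sum rule}

Section \ref{sumsec} uses only the symmetries of $\T$, reflection positivity across rows, and the bound \eqref{logbound}. Theorem \ref{sumrule} and Corollary \ref{null} therefore hold for every height function on the triangular lattice with these three properties, integrable or not. The later sections rely on the monotonicity of \eqref{odds} and on Theorem \ref{rsw}. For the loop $O(2)$ model with edge weight larger than $1/\sqrt2$ this monotonicity fails, and other crossing estimates, such as those of \cite{GM,GL}, would have to take its place.

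\subsection{Conclusion}

We have shown that uniform triangular ice at zero tilt is described at large scales by the Gaussian free field and its level lines. Two questions are not settled here. Theorem \ref{clethm} concerns the carpet, and we have not proved convergence of the individual closed loops as curves. Also, the domain wall boundary conditions of \cite{DG,DF} produce a tilted height function, for which the mirror symmetries behind \eqref{rule} are lost. Their fluctuations inside the arctic curve are not covered by our theorems.

\end{document}
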